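\documentclass[11pt]{amsart}
\usepackage[left=2.5cm,right=2.5cm,top=3.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}

\def\IA{\mathbb{A}}\def\IC{\mathbb{C}}\def\IG{\mathbb{G}}\def\IO{\mathbb{O}}\def\IV{\mathbb{V}}\def\IZ{\mathbb{Z}}
\def\DD{\mathcal{D}}\def\JJ{\mathcal{J}}\def\OO{\mathcal{O}}\def\WW{\mathcal{W}}
\def\gf{\mathfrak{g}}\def\mf{\mathfrak{m}}\def\ssf{\mathfrak{s}}\def\bb{\mathfrak{b}}\def\lf{\mathfrak{l}}
\def\slf{\mathfrak{sl}}\def\glf{\mathfrak{gl}}\def\sof{\mathfrak{so}}
\def\KL{\mathrm{KL}}\def\GL{\mathrm{GL}}\def\PGL{\mathrm{PGL}}\def\len{\mathrm{len}\,}
\def\sH{\mathsf{H}}\def\bg{\beta\gamma}\def\vac{|0\rangle}

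\title{Inverse Hamiltonian reduction for affine W-algebras at every level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that, at every level, inverting one generator of a non-principal affine W-algebra of type A produces the W-algebra of a larger nilpotent orbit tensored with free fields. This gives inverse Hamiltonian reduction for all comparable orbits in type A, by embeddings of ordinary vertex algebras and without completion. We determine exactly when the elementary embeddings descend to the simple quotients. The construction is functorial on the Kazhdan--Lusztig category and applies to every non-distinguished orbit of every simple Lie algebra. Equivariant embeddings of this kind exist for all adjacent pairs of orbits precisely in types A, $B_2$ and $B_3$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\mu=[\mu_1\ge\mu_2\ge\dots]$ be a partition of $N$, and let $\WW^k_\mu$ be the corresponding affine W-algebra of $\glf_N$ or $\slf_N$ at level $k\in\IC$. It is the value on $V^k(\gf)$ of the Drinfeld--Sokolov functor $H_\mu$, which is defined on the Kazhdan--Lusztig category $\KL_k$. For a positive coroot $\alpha=\epsilon_i-\epsilon_j$, the sequence $\mu+\alpha$ is obtained by moving a box from row $j$ to row $i$. Put $\len\alpha=j-i$.

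Butson and Nair \cite{BN} proved that, at generic level, the $\hbar$-adic version of $\WW^k_\mu$ embeds in a completed tensor product of the $\hbar$-adic version of $\WW^k_{\mu+\alpha}$ with localized free fields. Our first result removes the restriction on the level, the parameter $\hbar$ and the completion. It also identifies the target with a localization of the source. Write $\bg$ for the rank one $\beta\gamma$-system and $\Pi=\DD^{ch}(\IG_m)$ for the half-lattice vertex algebra.

\begin{thm}\label{thm:A}
Suppose that $\mu$ and $\mu+\alpha$ are partitions of $N$. For every $k\in\IC$ there is an embedding of vertex algebras
\[
\Psi:\WW^k_\mu\hookrightarrow \WW^k_{\mu+\alpha}\otimes\Pi\otimes\bg^{\otimes(\len\alpha-1)}
\]
which sends a strong generator $E$ to the coordinate on $\IG_m$. For every $M\in\KL_k$, taken with respect to $\GL_N$ or $\PGL_N$, there is a natural isomorphism
\[
H_\mu(M)[E^{-1}]\cong H_{\mu+\alpha}(M)\otimes\Pi\otimes\bg^{\otimes(\len\alpha-1)},
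\]
which extends $\Psi$ when $M=V^k(\gf)$. For a vertex algebra object $M$, the resulting map out of $H_\mu(M)$ is a homomorphism of vertex algebras.
\end{thm}

Here $[E^{-1}]$ means that the operator $E_{(-1)}$ is inverted. Every covering relation of the dominance order has the form $\mu<\mu+\alpha$, so composing these maps gives inverse reduction for all $\mu\le\lambda$. We also obtain reduction by stages at every level (Corollary \ref{cor:stages}).

Applications to representation theory usually require the simple quotient $\WW_{k,\mu}$, that is, the quotient of $\WW^k_\mu$ by its maximal graded ideal.

\begin{thm}\label{thm:simple}
Let $\gf=\slf_N$. The map $\Psi$ descends to an embedding
$\WW_{k,\mu}\hookrightarrow \WW_{k,\mu+\alpha}\otimes\Pi\otimes\bg^{\otimes(\len\alpha-1)}$
if and only if
\[
k_q:=q(k+N)-\sum_l\min(\mu_l,q)\ \notin\ \IZ_{\ge0}\qquad\text{for every integer } q \text{ with } \mu_j\le q\le\mu_i .
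\]
\end{thm}

Both theorems rest on a construction that works in all types (Theorem \ref{thm:general}). Write $\WW^k_f$ for the W-algebra of a nilpotent element $f$ with orbit $\IO_f$.

\begin{thm}\label{thm:alltypes}
Let $\gf$ be simple and let $f$ be a nilpotent element that is not distinguished. There is a distinguished nilpotent element $f'$ with $f\in\overline{\IO_{f'}}$ such that, for every $k\in\IC$, there is an embedding $\WW^k_f\hookrightarrow\WW^k_{f'}\otimes\DD$. Here $\DD$ is an algebra of chiral differential operators on a smooth affine variety of dimension $\frac12(\dim\IO_{f'}-\dim\IO_f)$.
\end{thm}

Inverse reduction has been expected to exist for all comparable orbits in all types \cite[\S2.2]{Feh2}. In the equivariant form constructed here, it does not. Let $\mathbf W^k_{G,f}$ be the equivariant W-algebra of \cite{Ara18}. An \emph{inverse reduction of localization type} from $f$ to $f'$ is a strongly $G(\OO)$-equivariant embedding $\mathbf W^k_{G,f}\hookrightarrow\mathbf W^k_{G,f'}\otimes\DD$, where $\DD$ is an algebra of chiral differential operators on a smooth irreducible affine variety $X$, whose image contains a nonconstant function on $X$. The equivariant embeddings of Theorem \ref{thm:general} all have this property.

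\begin{thm}\label{thm:sharp}
Let $G$ be simple and $k\in\IC$. Inverse reductions of localization type exist for all adjacent pairs $\IO_f<\IO_{f'}$ if and only if $G$ has type $A$, $B_2$ or $B_3$.
\end{thm}

We do not rule out embeddings that are not of localization type. Nor do we decide every individual pair of orbits outside these three types.

To prove Theorem \ref{thm:general}, we let the character in the Drinfeld--Sokolov complex vary over an affine space $Y$ through $f$. The cohomology of this family is $\WW^k_f$, up to a $\beta\gamma$-system. At a general point of $Y$ the character is conjugate to $f'$, and a gauge transformation makes the family constant there. These comparisons come from explicit maps of complexes, so the level plays no role.

\subsection{Relation to other work}

Inverse reduction goes back to Semikhatov \cite{Sem} and Adamovi\'c \cite{Ada}. Besides \cite{BN}, it is known for hook-type orbits at noncritical level \cite{Feh1,Feh2}, for $\slf_4$ and for Virasoro-type reductions at all levels \cite{FFFN,FKN}, and for the subregular orbit in type B \cite{FN1}. Reduction by stages in type A was proved at generic level in \cite{BN} and by Fasquel and Nakatsuka \cite{FN2}. Genra and Juillard \cite{GJ} proved it at all levels, under conditions that cover some of the adjacent pairs.

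Theorem \ref{thm:simple} was known for $\slf_2$ and $\slf_3$ \cite{Ada,AKR,ACG} and for the subregular orbit \cite{Feh1}. Already for hook-type orbits the question is left open in \cite{Feh2}.

Several of our tools have precedents. The deformation $h+\tau Z$ of a grading is taken from the work of Gomez, Gourevitch and Sahi on Whittaker models over local fields \cite{GGS}, and Theorem \ref{thm:general} can be viewed as a chiral counterpart of their results and those of \cite{JLS}. Lemma \ref{lem:shapiro} is a semi-infinite Shapiro lemma. Related changes of variables appear in \cite{AG,ACF}, and the splitting of free fields goes back to \cite{GS}. The idea of realizing inverse reduction as a localization is that of \cite{BN}, but we do not use the deformation theory on which that paper relies.

\section{Preliminaries}

\subsection{Graded vertex algebras and free fields}

All tensor products are algebraic. Gradings satisfy $\mathrm{wt}(a_{(n)}b)=\mathrm{wt}\,a+\mathrm{wt}\,b-n-1$, and $R_B=B/B_{(-2)}B$ is Zhu's Poisson algebra. If the weights of $B$ are nonnegative, then $B_0$ embeds in $R_B$ and commutes with all elements of weight less than $1$. A graded module is \emph{tame} if it is a sum of graded submodules whose weights are bounded below.

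A symplectic space $(\ssf,\omega)$ generates a vertex algebra $\bg(\ssf)$ with $[s_\lambda s']=\omega(s,s')$. If the nonnegative modes of $\ssf$ act locally nilpotently on a module $N$, and $N^{\ssf}$ is their joint kernel, then
\begin{equation}\label{eq:SvN}
N=\bg(\ssf)\otimes N^{\ssf}.
\end{equation}
When $N$ is a vertex algebra containing $\bg(\ssf)$, this is a decomposition of vertex algebras. We call $\ssf$ \emph{balanced} if it is graded, with weights in the open interval $(0,1)$, and $\omega$ pairs weight $a$ with weight $1-a$.

We use the following facts about chiral differential operators (cdos) on a smooth affine variety $X$ \cite{MSV,GMS}. A cdo $\DD$ is the vertex envelope of a vertex algebroid with $\DD_0=\OO(X)$, in which $\DD_1$ is an extension of the vector fields by the $1$-forms. It contains the functions $\OO(\JJ X)$ on the arc space, and its filtration by order has associated graded $\OO(\JJ T^*X)$. Isomorphisms of cdos are the identity on $\OO(X)$. Two cdos are isomorphic if $H^3_{\rm dR}(X)=0$, and the isomorphisms then form a torsor for the closed $2$-forms. In the presence of a torus action such a torsor has a fixed point, so the isomorphism can be chosen equivariant.

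Let $Y$ be an affine space with linear coordinates $y_p$. We let $\OO(Y)$ act on $\DD^{ch}(Y)$ through the commuting operators $y_{p,(-1)}$. For an \'etale map $X\to Y$ there is a cdo
\begin{equation}\label{eq:etale}
\DD^{ch}(X)=\OO(X)\otimes_{\OO(Y)}\DD^{ch}(Y)
\end{equation}
containing $\DD^{ch}(Y)$, and all modes of the $y_p$ are $\OO(X)$-linear.

\subsection{Drinfeld--Sokolov reduction}

Let $G$ be a connected simple group or $\GL_N$, with normalized invariant form $(\cdot|\cdot)$, and put $V=V^k(\gf)$. The category $\KL_k$ consists of the graded smooth $V$-modules on which $\gf[\![t]\!]$ integrates to $G(\OO)=G(\IC[\![t]\!])$. A vertex algebra object is a graded vertex algebra with a homomorphism from $V$ that makes it an object of $\KL_k$.

Fix an $\slf_2$-triple $(e,h,f)$, scaled so that $[h,f]=-f$, and a torus $T\subset G$ centralizing it. A \emph{grading element} is an element $x=h+Z$, where $Z$ is a rational cocharacter of $T$. By the graded Jacobson--Morozov theorem, every rational cocharacter $x$ of $G$ with $[x,f]=-f$ has this form for a suitable triple and torus. Write $\gf_j$ for the eigenspaces of $x$, and $G_0$ for its centralizer. We call $x$ \emph{positive} for $f$ if $\gf^f\subset\gf_{<1}$, and \emph{nonnegative} if $\gf^f\subset\gf_{\le1}$.

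Let $\mf\subset\gf_{>0}$ be a graded subalgebra with basis $(u_p)$ and structure constants $f_{pq}^r$. Let $\mathrm{Cl}(\mf)$ be its ghost system, with generators $b_p,c^p$. For a module $N$ over the level zero affine algebra $V(\mf)$, we write $H(\mf;N)$ for the total cohomology of $N\otimes\mathrm{Cl}(\mf)$ with respect to $Q_{(0)}$, where
\[
Q=\sum u_pc^p-\tfrac12\sum f_{pq}^r\,b_rc^pc^q .
\]
If $u$ normalizes $\mf$, we write $\hat u$ for the sum of $u$ and the ghost current that implements its action on $\mathrm{Cl}(\mf)$.

For $x=h$, the space $\gf_{1/2}$ is symplectic for $(f|[\cdot,\cdot])$. Denote the generators of $\bg(\gf_{1/2})$ by $\Phi_u$, and put $\Phi_u=0$ for $u\in\gf_{\ge1}$. The Drinfeld--Sokolov functor \cite{KRW} is
\[
H_f(M)=H\big(\gf_{>0};M\otimes\bg(\gf_{1/2})\big),\qquad u\mapsto u+\Phi_u+(f|u).
\]
We set $\WW^k_f=H_f(V)$ and $\mathbf W^k_{G,f}=H_f(\DD^{ch}_k(G))$.

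Every grading element $x$ defines an \emph{$x$-weight} on these complexes. A vector of $M$ of degree $d$ and $x$-eigenvalue $j$ has weight $d-j$. If $u_p\in\gf_j$, then $b_p$ and $\Phi_{u_p}$ have weight $1-j$, and $c^p$ has weight $j$. The word \emph{homogeneous} refers to all grading elements at once, or equivalently to the $h$-weight and the $T$-weight.

Let $S_f=f+\gf^e$ be the Slodowy slice. The following holds at every level, by \cite{KW04} and \cite[\S4]{Ara15}.
\begin{enumerate}[(W1)]
\item On $\KL_k$ the cohomology $H_f$ is concentrated in degree zero, so $H_f$ is exact.
\item $\WW^k_f$ is freely generated by fields indexed by a homogeneous basis of $\gf^f$. The field of $u\in\gf^f_j$ has $x$-weight $1-j$, and its image in $R_{\WW^k_f}=\OO(S_f)$ has differential $u$ at $f$. The Poisson structure on $\OO(S_f)$ is the usual one.
\item Let $\IV_\nu$ be the Weyl module induced from a simple $G$-module $V_\nu$. Then $H_f(\IV_\nu)$ has a homogeneous filtration, finite on each $h$-weight space and compatible with the Li filtration of $\WW^k_f$, whose associated graded is $\OO(\JJ S_f)\otimes V_\nu$.
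\end{enumerate}
If $x$ is nonnegative, (W2) shows that the $x$-weights of $\WW^k_f$ are nonnegative, and (W3) shows that those of $H_f(\IV_\nu)$ are bounded below. A finitely generated object of $\KL_k$ has a finite filtration by quotients of Weyl modules. Hence $H_f(M)$ is tame for every $M\in\KL_k$.

\subsection{Natural morphisms}

For each functor $\sH$ on $\KL_k$ considered below, $\sH(V)$ is a vertex algebra, $\sH(M)$ is a module over it, and $\sH(A)$ is a vertex algebra for every vertex algebra object $A$. By a \emph{natural morphism} we mean a natural transformation that respects these structures. The symbol $\cong$ between such functors denotes a natural isomorphism in this sense.

Each right current of $\DD^{ch}_k(G)$ is the image of $\vac$ under a $V$-module map $V\to\DD^{ch}_k(G)$. A natural morphism therefore preserves the right currents. In other words, its value on $\DD^{ch}_k(G)$ is strongly $G(\OO)$-equivariant.

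\section{Gauge transformations and cancellation of free fields}

\subsection{Gauge transformations}

\begin{lem}\label{lem:gauge}
Let $L$ be a connected affine algebraic group. Let $C$ be a vertex superalgebra with a homomorphism $V^\kappa(\lf)\to C$ for which $\lf[\![t]\!]$ integrates to $L(\OO)$. Let $\DD$ be a cdo on $X$ and $l:X\to L$ a morphism. Then there are a cdo $\DD'$ on $X$ and an isomorphism
\[
\Theta:C\otimes\DD'\xrightarrow{\ \sim\ }C\otimes\DD
\]
which is the identity on $\OO(\JJ X)$ and sends $v\in C$ to the $C$-valued function $\rho(v):\mathbf p\mapsto l(\mathbf p)v$ on $\JJ X$. There are compatible isomorphisms $N\otimes\DD'\to N\otimes\DD$, natural in the $L(\OO)$-integrable $C$-module $N$.
\end{lem}

\begin{proof}
Define $\rho:N\to N\otimes\OO(\JJ X)$ by the same formula. For $g\in L(\OO)$, the commutator formula integrates to $gY(v,z)g^{-1}=Y(g(t+z)v,z)$. The field of $\varphi\in\OO(\JJ X)$ acts on $\OO(\JJ X)$ as multiplication by $\varphi(\mathbf p(t+z))$. Hence $\rho(v_{(m)}n)=\rho(v)_{(m)}\rho(n)$ for all $m$.

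Write $dl\,l^{-1}=\sum\theta^aJ_a$ in a basis $(J_a)$ of $\lf$. For $\xi\in\DD_1$ with underlying vector field $\bar\xi$, put
\[
\xi'=\xi-\sum J_a\otimes\theta^a(\bar\xi)\in V^\kappa(\lf)\otimes\DD .
\]
For $m\ge0$, the mode $\xi_{(m)}$ acts on $\OO(\JJ X)$ as the vector field $t^m\bar\xi$. The derivative of $\rho(n)$ along this vector field is
\[
\sum_{a}\sum_{j\ge0}\big(J_{a,(m+j)}\otimes\theta^a(\bar\xi)_{(-j-1)}\big)\rho(n).
\]
It follows that $\xi'_{(m)}\rho(n)=0$ for $m\ge0$.

For $\varphi\in\OO(X)$ we have $\varphi_{(-1)}\xi'=(\varphi_{(-1)}\xi)'$ and $\xi'_{(0)}\varphi=\bar\xi(\varphi)$, and $\xi'_{(1)}\eta'\in\OO(X)$. By the Maurer--Cartan equation, $\xi'_{(0)}\eta'$ differs from $(\xi_{(0)}\eta)'$ by a $1$-form. So $\OO(X)$ and the elements $\xi'$ form a vertex algebroid whose envelope is a cdo $\DD'$.

The vectors $\rho(n)$ are killed by all nonnegative modes of $\DD'$. In particular $\rho(C)$ commutes with $\DD'$, and $n\otimes d\mapsto d_{(-1)}\rho(n)$ is a map of modules, and of vertex algebras when $N$ is one. It preserves the order filtrations. Its associated graded is the $\OO(\JJ T^*X)$-linear extension of $\rho$, which is inverted by the same construction for $l^{-1}$.
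\end{proof}

\subsection{Cancellation}

\begin{lem}\label{lem:pair}
Let $B$ have nonnegative weights. Let $\beta,\gamma\in B$ have weights $1-a$ and $a$, where $0<a<1$, and suppose that $\beta_{(0)}\gamma=\vac$. Then $\beta,\gamma$ generate a $\beta\gamma$-system. If $\beta'$ has weight $1-a$ and $\beta'_{(0)}\gamma=\vac$, there is a natural isomorphism $N^{\beta,\gamma}\cong N^{\beta',\gamma}$ on tame modules. The same holds with the roles of $\beta$ and $\gamma$ exchanged. These isomorphisms fix $B_0$.
\end{lem}

\begin{proof}
The $n$-th products among $\beta,\gamma$ have negative weight for $n\ge1$, so they vanish. Skew-symmetry then gives $\beta_{(0)}\beta=\gamma_{(0)}\gamma=0$. The nonnegative modes of $\beta$ and $\gamma$ lower the weight, so \eqref{eq:SvN} applies to every tame $N$.

Let $N^\gamma$ be the joint kernel of the $\gamma_{(n)}$ with $n\ge0$. By \eqref{eq:SvN}, the map
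\[
N^{\beta,\gamma}\longrightarrow N^\gamma\Big/\sum_{n<0}\gamma_{(n)}N^\gamma
\]
is an isomorphism, and its target does not involve $\beta$. If $N$ is a vertex algebra, then $\gamma$ is central in the subalgebra $N^\gamma$ and the target is the quotient by the ideal it generates. To exchange the roles, use the pair $(\gamma,-\beta)$.
\end{proof}

\begin{prop}\label{prop:cancel}
Let $x$ be positive for $f$, let $\ssf$ and $\ssf_0$ be balanced, and let $\DD$ be a cdo on an irreducible $X$. Put $\sH=H_f\otimes\bg(\ssf)\otimes\DD$, and let $\bg(\ssf_0)\to\sH(V)$ be a graded homomorphism. After shrinking $X$, there are a decomposition $\ssf\cong\ssf_0\oplus\ssf_1$, a cdo $\DD'$ on $X$, and a graded isomorphism
\[
\sH^{\ssf_0}\cong H_f\otimes\bg(\ssf_1)\otimes\DD'
\]
which is the identity on $\OO(X)$. No shrinking is needed if $X$ is a point or $\IG_m$. If $X$ is a point and the data are homogeneous, then the isomorphism can be chosen homogeneous.
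\end{prop}

\begin{proof}
By induction we may assume that $\ssf_0$ is spanned by a pair $\beta,\gamma$ as in Lemma \ref{lem:pair}. Put $B=\sH(V)$. Then $B_0=\OO(X)$ and $R_B=\OO(S_f\times\ssf^*\times T^*X)$.

An element $v\in B$ of weight less than $1$ defines a function that is constant on the fibres of $T^*X$. Let $v_{\rm lin}:X\to\ssf$ be its differential in the direction of $\ssf^*$ along $\{f\}\times\{0\}\times X$. The Poisson tensor of $S_f$ vanishes at $f$. Hence, for $v,w$ of weights $1-a$ and $a$,
\begin{equation}\label{eq:lin}
v_{(0)}w=\omega(v_{\rm lin},w_{\rm lin})\in\OO(X).
\end{equation}
In particular $\gamma_{\rm lin}$ vanishes nowhere.

Let $L$ be the group of graded symplectic automorphisms of $\ssf$. It is a product of general linear and symplectic groups, and it acts on $\bg(\ssf)$ through quadratic currents of weight one. After shrinking $X$, we can write $\gamma_{\rm lin}=l\cdot s^*$ with $l:X\to L$ and a constant $s^*\in\ssf$ of weight $a$. If $\OO(X)$ is a principal ideal domain this is possible on all of $X$, since a unimodular vector then extends to a basis, or to a symplectic basis. If $X$ is a point, take $l=1$.

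Choose $s\in\ssf$ of weight $1-a$ with $\omega(s,s^*)=1$, homogeneous if $\gamma$ is. By \eqref{eq:lin} we have $(l\cdot s)_{(0)}\gamma=\vac$. After transport by the isomorphism of Lemma \ref{lem:gauge}, we may therefore assume that $s_{(0)}\gamma=\vac$. Two applications of Lemma \ref{lem:pair} give
\[
\sH^{\beta,\gamma}\cong\sH^{s,\gamma}\cong\sH^{s,s^*}.
\]
The last functor has the required form, with $\ssf_1=\{s,s^*\}^\perp$.
\end{proof}

\section{Drinfeld--Sokolov reduction in families}

Let $x$ be a grading element. Given a morphism $\pi:X\to\gf_{-1}$ and a cdo $\DD$ on $X$, define
\[
\sH_x(\pi,\DD)(M)=H(\gf_{\ge1};M\otimes\DD),\qquad u\mapsto u+(\pi|u).
\]
If $\pi$ is the inclusion of an affine subspace $Y$ and $\DD=\DD^{ch}(Y)$, we write $\sH_x(Y)$. Thus $\sH_x(f)$ is the reduction at the constant character $f$. If $Y$ is $T$-stable and passes through $f$, then $\sH_x(Y)$ carries all the gradings of the previous sections: for any grading element, the coordinate $(\,\cdot-f|u)$ has the same weight as $u\in V$.

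\subsection{Two operations on BRST complexes}

\begin{lem}\label{lem:shapiro}
Let $\mf\subset\mf'\subset\gf_{>0}$ be homogeneous subalgebras with $[\mf',\mf']\subset\mf$. Let $N$ be a $V(\mf')$-module on which the nonnegative modes of $\mf'$ act locally nilpotently. There is a natural homogeneous isomorphism
\[
H(\mf;N)\cong H\big(\mf';N\otimes\DD^{ch}((\mf'/\mf)^*)\big),
\]
where $u\in\mf'$ acts by $u+y_u$, and $y_u$ is the linear function defined by $u$.
\end{lem}

\begin{proof}
By induction, assume that $\mf'=\mf\oplus\IC a$ with $a$ homogeneous. Let $y=y_a$, let $\xi$ be the conjugate field, so that $\xi_{(0)}y=\vac$, and let $b,c$ be the ghosts of $a$. The charge of the second complex is $Q'=Q+(\hat a+y)c$, where $Q$ is the charge for $\mf$.

The field $\hat a$ commutes with itself and with $Q$. Indeed, $\hat a_{(0)}\hat a=\hat a_{(0)}Q=0$ by invariance. The only other possible products are $\hat a_{(1)}\hat a\in\IC\vac$ and $\hat a_{(1)}Q\in\sum\IC c^p$, and these vanish because they have positive $x$-eigenvalue.

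Consider the derivation
\[
R=(\xi\hat a)_{(0)}=\sum_{n\in\IZ}\xi_{(n)}\hat a_{(-n-1)}.
\]
Its summands commute, and all but finitely many of them kill any given vector. Each summand contains a nonnegative mode, so it is locally nilpotent. Thus $e^{-R}$ is an automorphism, defined compatibly on modules. Since $Ry=\hat a$ and $R\hat a=RQ=Rc=0$, we get $e^{-R}Q'=Q+yc$.

The complex for $Q+yc$ is the tensor product of the complex for $\mf$ with the Koszul complex on $y,\xi,b,c$. The cohomology of the latter is $\IC\vac$.
\end{proof}

\begin{lem}\label{lem:conj}
For every $l:X\to G_0$ there is a cdo $\DD'$ on $X$ with $\sH_x(\pi,\DD')\cong\sH_x(l\cdot\pi,\DD)$. The isomorphism preserves $x$-weights and is the identity on $\OO(X)$. It is homogeneous if the data are $T$-equivariant.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:gauge} to $C=V\otimes\mathrm{Cl}(\gf_{\ge1})$ with the currents $\hat u$, for $u\in\gf_0$. The charge defining $\sH_x(\pi,\DD')$ is $Q+\sum(\pi|u_p)c^p$.

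We have $\hat u_{(0)}Q=0$ by invariance. The element $\hat u_{(1)}Q$ is a combination of the $c^p$ with $x$-eigenvalue zero, so it vanishes, and the higher products vanish for degree reasons. Thus $\Theta$ fixes $Q$. On the span of the $c^p$ the group $G_0(\OO)$ acts through the coadjoint action of $G_0$. Hence $\Theta$ sends $\sum(\pi|u_p)c^p$ to $\sum(l\cdot\pi|u_p)c^p$.
\end{proof}

\subsection{Changing the grading}

Let $x=h+Z$ be nonnegative for $f$, and put
\[
Y=f+\gf^e_{-1},\qquad \ssf_x(f)=\bigoplus_{0<j<1}\gf_j/\gf^f_j .
\]
The form $(f|[\cdot,\cdot])$ makes $\ssf_x(f)$ a balanced space, where $\gf_j$ has weight $1-j$. The space $\gf^e_{-1}$ is dual to $\gf^f_1$, so $Y=\{f\}$ when $x$ is positive. The eigenvalues of $h$ on $\gf^f$ are at most $0$. Hence those of $Z$ are positive on $\gf^f_1$ and negative on $\gf^e_{-1}$.

\begin{prop}\label{prop:wall}
There is a homogeneous isomorphism $\sH_x(Y)\cong H_f\otimes\bg(\ssf_x(f))$.
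\end{prop}

\begin{proof}
For rational $\tau\in[0,1]$ put $x_\tau=h+\tau Z$. This is positive for $\tau<1$. Let $Y_\tau$ be the corresponding affine space, and let $P(\tau)$ be the assertion for $x_\tau$.

We first prove $P(0)$. Apply Lemma \ref{lem:shapiro} to $\gf_{\ge1}\subset\gf_{>0}$ and $N=M\otimes\bg(\gf_{1/2})$. It identifies $\sH_h(f)\otimes\bg(\gf_{1/2})$ with the cohomology of a complex in which $u\in\gf_{1/2}$ acts by $u+\Phi_u+y_u$. The fields $\Phi_u+y_u$ have the same brackets as the $\Phi_u$. Splitting off their orthogonal complement among the generators, we obtain
\[
\sH_h(f)\otimes\bg(\gf_{1/2})\cong H_f\otimes\bg(\gf_{1/2}\oplus\gf_{1/2}).
\]
Proposition \ref{prop:cancel} now gives $P(0)$.

Call $\tau$ \emph{critical} if $\tau\in\{0,1\}$, or if an eigenvalue of $\mathrm{ad}\,x_\tau$ that varies with $\tau$ equals $0$ or $1$. There are finitely many critical values. It suffices to show that $P(\tau_0)$ and $P(\tau)$ are equivalent when $\tau_0$ is critical and $\tau$ lies in an adjacent interval of noncritical values.

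In the rest of the proof, $\gf_j$ refers to $x_{\tau_0}$, and superscripts $+,0,-$ record the sign of the eigenvalue of $(\tau-\tau_0)Z$. The subalgebra that defines $\sH_{x_\tau}(f)$ is $\gf_{>1}\oplus\gf_1^0\oplus\gf_1^+$. Lemma \ref{lem:shapiro} therefore gives
\[
\sH_{x_\tau}(f)\cong\sH_{x_{\tau_0}}(f+\gf_{-1}^+).
\]
We have $\gf^e_{-1}\subset\gf_{-1}^+$, because this space vanishes unless $\tau_0=1$, and in that case $\tau<\tau_0$. Choose a homogeneous complement $\bb$ to $\gf^f\cap\gf_0^+$ in $\gf_0^+$. Then $\gf_{-1}^+=[\bb,f]\oplus\gf^e_{-1}$. The map
\[
\bb\times Y_{\tau_0}\to f+\gf_{-1}^+,\qquad (u,y)\mapsto e^{\mathrm{ad}\,u}y,
\]
is equivariant for a contracting action of $\IG_m$, and its differential at the fixed point is invertible. So it is an isomorphism.

Apply Lemma \ref{lem:conj} with $l(u,y)=e^u$. The resulting cdo on the affine space $\bb\times Y_{\tau_0}$ is $T$-equivariantly isomorphic to the standard one. Hence
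\begin{equation}\label{eq:wall}
\sH_{x_\tau}(f)\cong\sH_{x_{\tau_0}}(Y_{\tau_0})\otimes\bg(\bb\oplus\bb^*).
\end{equation}
The form $(f|[\cdot,\cdot])$ identifies $\bb^*$ with $\gf_1^-/\gf_1^f$, so
\[
\ssf_{x_\tau}(f)\cong\ssf_{x_{\tau_0}}(f)\oplus\bb\oplus\bb^* .
\]
Thus $P(\tau_0)$ implies $P(\tau)$. The converse follows from \eqref{eq:wall} and Proposition \ref{prop:cancel}, applied to the positive grading element $x_\tau$.
\end{proof}

\section{Inverse Hamiltonian reduction in arbitrary type}

\subsection{The construction}

Let $x$ be nonnegative for $f$, and suppose that $r=\dim\gf^f_1=\dim Y$ is nonzero. The group $G_0$ has finitely many orbits on $\gf_{-1}$. Let $f'$ lie in the open one, and put $n=\frac12(\dim\IO_{f'}-\dim\IO_f)-r$.

\begin{thm}\label{thm:general}
For every $k\in\IC$ there are an \'etale map $\pi:X\to Y$ from an irreducible affine variety, a cdo $\DD$ on $X$, and a natural morphism
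\[
\Psi:H_f\longrightarrow H_{f'}\otimes\DD\otimes\bg^{\otimes n}
\]
that preserves $x$-weights and has the following properties.
\begin{enumerate}[(i)]
\item The $x$-weight zero part of $\WW^k_f$ is $\OO(Y)$, and $\Psi$ restricts to $\pi^*$ on it.
\item The kernel of $\Psi$ on $H_f(M)$ is the $\OO(Y)$-torsion. In particular $\Psi$ is injective on $\WW^k_f$ and on $\mathbf W^k_{G,f}$.
\item If $r=1$, we can take $X=\IG_m$ and $\DD=\Pi$. Suppose also that a cocharacter of $T$ acts on $\gf^e_{-1}$ with weight one, and let $E$ be a linear coordinate on $Y$ that vanishes at $f$. Then we can take $X=Y\smallsetminus\{f\}$, and $\Psi$ identifies its target with $H_f[E^{-1}]$.
\end{enumerate}
\end{thm}

\begin{proof}
The element $x$ is positive for $f'$. Indeed, $[\gf_0,f']=\gf_{-1}$ gives $\gf^{f'}_1=0$. Injectivity of $\mathrm{ad}\,f$ on $\gf_{>1}$ is an open and $G_0$-invariant condition on $f\in\gf_{-1}$, so it passes to $f'$.

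Since $\gf_{-1}=[\gf_0,f]\oplus\gf^e_{-1}$, the space $Y$ meets the open orbit, and we may assume that $f'\in Y$. The orbit map $G_0\to G_0f'$ is smooth, so it has sections \'etale locally. We obtain an \'etale map $\pi:X\to Y$ and a map $l:X\to G_0$ with $\pi=l\cdot f'$. If $r=1$, take $X=\IG_m$ and let $l$ be a cocharacter of $T$ that acts nontrivially on $\gf^e_{-1}$, with weight one when this is possible.

Proposition \ref{prop:wall}, applied to both $f$ and $f'$, and Lemma \ref{lem:conj} give
\begin{equation}\label{eq:chain}
H_f\otimes\bg(\ssf_x(f))\cong\sH_x(Y)\longrightarrow\sH_x(\pi,\DD^{ch}(X))\cong H_{f'}\otimes\bg(\ssf_x(f'))\otimes\DD'.
\end{equation}
The middle arrow is induced by $\DD^{ch}(Y)\subset\DD^{ch}(X)$. Pass to the joint kernel of the nonnegative modes of $\ssf_x(f)$ on both sides, and apply Proposition \ref{prop:cancel} on the right. This defines $\Psi$.

The form $(f|[\cdot,\cdot])$ pairs $\gf_j$ with $\gf_{1-j}$, so
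\begin{equation}\label{eq:dim}
\dim\IO_f=2\dim(\gf_{\ge1}/\gf^f_{\ge1})+\dim\ssf_x(f).
\end{equation}
Comparing with the same formula for $f'$ gives $\dim\ssf_x(f')-\dim\ssf_x(f)=2n$, as required.

(i) Functions on $Y$ are cocycles of weight zero, so they define a homomorphism $\OO(Y)\to(\WW^k_f)_0$. Its composite with $\Psi$ is $\pi^*$, so it is injective. Both sides have the $T$-character of $\mathrm{Sym}\,\gf^f_1$, whose weight spaces are finite-dimensional because $Z$ is positive on $\gf^f_1$. So it is bijective.

(ii) The differential involves $\DD^{ch}(X)$ only through modes of the coordinates of $Y$, so it is $\OO(X)$-linear. By \eqref{eq:etale} and flatness,
\begin{equation}\label{eq:basechange}
\sH_x(\pi,\DD^{ch}(X))=\OO(X)\otimes_{\OO(Y)}\sH_x(Y).
\end{equation}
Hence the kernel of $\Psi$ is torsion. The target of $\Psi$ is torsion-free, since $\mathrm{gr}\,\DD$ is a domain, so the kernel is all of the torsion. As $\OO(Y)$ embeds in $\OO(S_f)$, (W3) shows that $H_f(\IV_\nu)$ is torsion-free. This covers $V$. It also covers $\DD^{ch}_k(G)$, by (W1): this module is induced from the functions on $G(\OO)$, so it has an increasing exhaustive filtration by Weyl modules.

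(iii) Every cdo on $\IG_m$ is isomorphic to $\Pi$, and Proposition \ref{prop:cancel} needs no shrinking. If $l$ has weight one, then $\pi$ is the inclusion of $\{E\ne0\}$, and \eqref{eq:basechange} is $\sH_x(Y)[E^{-1}]$. The modes of $\ssf_x(f)$ commute with $E_{(-1)}$, so their joint kernel on this space is $H_f[E^{-1}]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alltypes}]
If $f$ is not distinguished, we can choose $T\ne1$ and $Z\ne0$. Then $Z$ has a positive eigenvalue on $\gf$, and hence on $\gf^f$, because its eigenspaces are $\slf_2$-modules. Rescale $Z$ so that the largest eigenvalue of $h+Z$ on $\gf^f$ is $1$. Theorem \ref{thm:general} leads to a strictly larger orbit, and we repeat until the orbit is distinguished. A tensor product of cdos is a cdo on the product of the varieties.
\end{proof}

\subsection{Examples}

\begin{exm}\label{ex:min}
Let $\gf$ be simple with highest root $\theta$, and take $f=0$ and $x=\theta^\vee/2$. Then $r=1$ and $f'$ is minimal. For every $k$ we obtain
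\[
V^k(\gf)\hookrightarrow\WW^k_{f_{\min}}\otimes\Pi\otimes\bg^{\otimes(h^\vee-2)} .
\]
\end{exm}

\begin{exm}\label{ex:codim2}
Let $x$ be the Dynkin element of $f'$. Suppose that $f\in\gf_{-1}$ and $\dim\IO_{f'}-\dim\IO_f=2$. Then $\gf^f_1\neq0$, since $f$ is not in the open orbit. Formula \eqref{eq:dim} forces $\dim\gf^f_1=1$ and $\gf^f_{>1}=0$. Hence $\WW^k_f\hookrightarrow\WW^k_{f'}\otimes\Pi$ for every $k$.
\end{exm}

\section{Inverse Hamiltonian reduction in type A}

\subsection{Localization and reduction by stages}

Let $G=\GL_N$ or $\PGL_N$. Decompose $\IC^N=\bigoplus U_l$ into simple $\slf_2$-modules of dimensions $\mu_l$, and let $T$ act by scalars on each $U_l$. Fix rows $i<j$ and put $\alpha=\epsilon_i-\epsilon_j$. For now, $\mu+\alpha$ need not be decreasing. Let $Z$ act on $U_l$ by $\mu_l/2+\delta_l$, where $\delta_i=\frac12$, $\delta_j=-\frac12$, and $\delta_l=0$ otherwise. The eigenvalues of $x=h+Z$ are then
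\begin{equation}\label{eq:eig}
1,\dots,\mu_i\ \text{ on }U_i,\qquad 0,\dots,\mu_j-1\ \text{ on }U_j,\qquad \tfrac12,\dots,\mu_l-\tfrac12\ \text{ on the other }U_l .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The eigenvalues of $x$ on the elements of $\mathrm{Hom}(U_m,U_l)$ that commute with $f$ are
\[
\delta_l-\delta_m-\max(0,\mu_m-\mu_l)-s,\qquad 0\le s<\min(\mu_l,\mu_m).
\]
They are at most $1$, with equality only for $(l,m,s)=(i,j,0)$. So $x$ is nonnegative and $r=1$. The weight zero generator $E$ has $T$-weight $\alpha$, and the cocharacter that scales $U_j$ acts on $\gf^e_{-1}$ with weight one.

A general element of $\gf_{-1}$ has maximal rank on every composite between eigenspaces. By \eqref{eq:eig}, its Jordan chains on the integer eigenvalues are $0,\dots,\mu_i$ and $1,\dots,\mu_j-1$, and its other chains are those of $f$. So $f'$ has Jordan type $\mu+\alpha$.

If $\mu+\alpha$ is a partition, the formula $\dim\glf_N^f=\sum(2l-1)\mu_l$ gives $n=j-i-1$. Now apply Theorem \ref{thm:general}.
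\end{proof}

Suppose that $\mu+\alpha$ is a partition. For $i<l<j$, let $\beta_l$ and $\gamma_l$ be the generators of $x$-weight $\frac12$ and of $T$-weights $\epsilon_i-\epsilon_l$ and $\epsilon_l-\epsilon_j$. Their brackets lie in $(\WW^k_\mu)_0=\IC[E]$. Comparing $T$-weights, the only ones that can be nonzero are $\beta_{l,(0)}\gamma_l=c_lE$ and their opposites. The linear part of the Poisson bracket at $f$ is the Lie bracket of $\gf^f$, and the composite $U_j\to U_l\to U_i$ of the corresponding injections is nonzero. So $c_l\ne0$.

\begin{cor}\label{cor:stages}
For every $k\in\IC$ and $M\in\KL_k$, the BRST cohomology of $H_\mu(M)$ with respect to the commuting constraints $E=1$ and $\gamma_l=0$, for $i<l<j$, is concentrated in degree zero and is naturally isomorphic to $H_{\mu+\alpha}(M)$.
\end{cor}

\begin{proof}
The operator $E_{(-1)}-1$ is null-homotopic, so we may replace $H_\mu(M)$ by $H_\mu(M)[E^{-1}]$. The fields $c_l^{-1}E^{-1}\beta_l$ and $\gamma_l$ generate $\bg^{\otimes(j-i-1)}$. By Theorem \ref{thm:A} and Proposition \ref{prop:cancel}, the complementary tensor factor is $H_{\mu+\alpha}(M)\otimes\Pi$, with $E\in\Pi$. The constraints now act only on the free fields. There they give Koszul complexes with cohomology $\IC$, where for $\Pi$ we first replace $\IG_m$ by $\IA^1$ using the same homotopy.
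\end{proof}

\subsection{Simple quotients}

Let $\gf=\slf_N$ and $G=\PGL_N$. Write $\WW=\WW^k_\mu$, let $I_\mu$ be its maximal graded ideal, and put $E^n=E_{(-1)}^n\vac$. The Lie algebra of $T$ acts by zero modes of currents in $\WW$, so an ideal is graded by $h$-weight if and only if it is graded by $x$-weight. Put $N_q=\sum_l\min(\mu_l,q)$, so that $k_q=q(k+N)-N_q$.

We use four further results.
\begin{enumerate}[(a)]
\item $\WW$ is the specialization of a vertex algebra over $\IC[k]$ that is freely generated by the fields in (W2) \cite[\S2.2]{Gen}.
\item For generic $k$, the pairing $v_{(2\Delta-1)}w$ on the span of the generators of $h$-weight $\Delta$ is nondegenerate \cite[Theorems 3.5 and 3.6]{CL}.
\item Cutting a pyramid between two columns gives an injective homomorphism from its $\glf_N$ W-algebra to the tensor product of the W-algebras of the two pieces. It preserves the shifted level $k+N$ and commutes with the injective Miura maps \cite[Theorem B]{Gen}.
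\item Let $k'+m=p/q$, with $p\ge m$ and $p,q$ coprime. The maximal ideal $J\subset V^{k'}(\slf_m)$ is generated by a singular vector of weight $n\theta$ and degree $nq$, where $n=p-m+1$ \cite{KW88}. Moreover $H_{f}(V^{k'}(\slf_m)/J)=0$ if $f$ has a Jordan block of size greater than $q$ \cite[\S\S4--5]{Ara15}.
\end{enumerate}

\begin{lem}\label{lem:ideal}
Let $\mu_j\le q\le\mu_i$, let $p\ge N_q$ be coprime to $q$, and put $k+N=p/q$ and $n=p-N_q+1$. Then $\WW$ has an ideal that contains $E^n$ and no smaller power of $E$.
\end{lem}

\begin{proof}
Suppose first that $q=\mu_1$, so that $\mu_i=q$ and $N_q=N$. Let $J$ be as in (d). The element $f'$ has a Jordan block of size $q+1$, so $H_{f'}(V/J)=0$. By Theorem \ref{thm:general}(iii), some power of $E$ lies in the ideal $H_f(J)$.

By (W1), $H_f(J)$ is a quotient of $H_f(\IV_{n\theta})$, where the top of $\IV_{n\theta}$ is placed in degree $nq$. By \eqref{eq:eig}, the extreme eigenvalues of $x$ on $\IC^N$ are $q$ and $0$. Both are simple, and they occur in $U_i$ and $U_j$ respectively. So the largest eigenvalue of $x$ on $V_{n\theta}$ is $nq$, and its eigenspace is a line of $T$-weight $n\alpha$.

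By (W3), the $x$-weight zero part of $H_f(\IV_{n\theta})$ is therefore generated over $\IC[E_{(-1)}]$ by one vector of $T$-weight $n\alpha$. Its image in $\IC[E]$ is nonzero, so that image is the ideal $(E^n)$.

For general $q$, use the pyramid whose grading element $x^\circ$ is obtained by setting all $\delta_l=0$. Its W-algebra is $\sH_{x^\circ}(f)(V)$, which Proposition \ref{prop:wall} identifies homogeneously with $\WW$, and likewise for $\glf_N$ and for smaller pyramids. Cut after the first $q$ columns. By (c) we obtain an injection
\[
\WW\to\WW^{k'}_\nu\otimes B,\qquad \nu_l=\min(\mu_l,q),\quad k'+N_q=k+N,
\]
for some vertex algebra $B$. It preserves $x^\circ$-weights and $T$-weights, because the Miura maps do.

The element $E$ has $x^\circ$-weight one and $T$-weight $\alpha$. Row $j$ lies entirely in the first piece, so the only such elements of the target are the multiples of $E_\nu\otimes\vac$, where $E_\nu$ is the analogous generator of $\WW^{k'}_\nu$. Since $\nu_1=\nu_i=q$, the first case applies to $\nu$, and we pull back the ideal obtained there.
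\end{proof}

\begin{prop}\label{prop:nilp}
We have $E^n\in I_\mu$ if and only if $k_q\in\{0,\dots,n-1\}$ for some integer $q$ with $\mu_j\le q\le\mu_i$.
\end{prop}

\begin{proof}
Let $u$ be a homogeneous element of the $\IC[k]$-form in (a), of integral $x$-weight $w$ and of $T$-weight $-m\alpha$, where $m\ge1$. Put $u^{[0]}=u_{(w-1)}$ and $u^{[s+1]}=[u^{[s]},E_{(-1)}]$. The operator $u^{[s]}$ is a combination of modes of elements of $x$-weight at most $w-s$, so it vanishes for $s>w$. Also $u^{[s]}\vac=c_s(k)E^{s-m}$ for a polynomial $c_s$, which is zero for $s<m$. Therefore
\[
u_{(w-1)}E^n=P_u(n,k)\,E^{n-m},\qquad P_u(n,k)=\sum_{s=m}^{w}\binom ns c_s(k)\in\IC[n,k].
\]
By Lemma \ref{lem:ideal}, $P_u$ vanishes at infinitely many points of the line $n-1=k_q$, for each $q$ in the stated range. So it vanishes on the whole line.

Suppose that $k_q=n_0-1$ with $1\le n_0\le n$. The ideal generated by $E^{n_0}$ is spanned by derivatives of the vectors $u_{(s)}E^{n_0}$. Its part of $x$-weight zero and $T$-weight zero is thus spanned by the vectors $P_u(n_0,k)\vac$ with $m=n_0$, and these vanish. The ideal is proper, so $E^n\in I_\mu$.

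For the converse, note that $E$ has $h$-weight $\Delta=1+(\mu_i-\mu_j)/2$. Let $F$ be the generator of the same $h$-weight and of $T$-weight $-\alpha$. Its $x$-weight is $2\Delta$, so $P_F$ has degree at most $2\Delta$ in $n$. It is divisible by $n$ and by the $2\Delta-1$ distinct polynomials $n-1-k_q$. Hence
\begin{equation}\label{eq:P}
F_{(2\Delta-1)}E^n=c\,n\prod_{q=\mu_j}^{\mu_i}(n-1-k_q)\;E^{n-1},\qquad c=\frac{c_{2\Delta}(k)}{(2\Delta)!}.
\end{equation}

We claim that $c$ is a nonzero constant. The commutator formula gives $F^{[2\Delta]}\vac=\pm E_{(0)}^{2\Delta}F$. This element has $x$-weight zero, so it can be computed in the Poisson algebra $\OO(S_f)$. There $E$ and $F$ are fixed linear coordinates, because their homogeneous components are one-dimensional. So $c$ does not depend on $k$. Taking $n=1$ in \eqref{eq:P} and using (b) shows that $c\ne0$.

If no $k_q$ lies in $\{0,\dots,n-1\}$, then \eqref{eq:P} shows that $F_{(2\Delta-1)}^nE^n$ is a nonzero multiple of $\vac$. Hence $E^n\notin I_\mu$.
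\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
Let $B=\WW_{k,\mu+\alpha}\otimes\Pi\otimes\bg^{\otimes(\len\alpha-1)}$, and let $\bar\Psi:\WW\to B$ be the induced map. Its kernel is a proper graded ideal, so it lies in $I_\mu$. By Proposition \ref{prop:nilp}, it suffices to show that $\bar\Psi(I_\mu)\neq0$ exactly when $I_\mu$ contains a power of $E$. One direction holds because $\bar\Psi(E^n)\ne0$.

Suppose that $\bar\Psi(I_\mu)\ne0$, and put $K=\bigcup_nE_{(-1)}^{-n}\bar\Psi(I_\mu)$. We show that $K$ is an ideal of $B$. It is stable under $\partial$ and the modes of $\WW$, because each of these operators is killed by a power of $\mathrm{ad}\,E_{(-1)}$. Write $Y(E,z)=E_{(-1)}+\sigma(z)$. Then
\[
Y(E^{-1},z)=\sum_{s\ge0}(-\sigma(z))^sE_{(-1)}^{-s-1},
\]
and each coefficient is a finite sum on any given vector. So $K$ is stable under the modes of $E^{-1}$.

It remains to see that $\bar\Psi(\WW)$ and $E^{-1}$ generate $B$. The operator $(E^{-1})_{(-1)}E_{(-1)}-1$ is locally nilpotent, so $E_{(-1)}$ is invertible on the subalgebra that they generate. By Theorem \ref{thm:A}, this subalgebra is $B$.

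The algebras $\Pi$ and $\bg$ are simple, so $B$ has no proper nonzero graded ideal. Thus $\vac\in K$, which means that $E^n\in I_\mu+\ker\bar\Psi=I_\mu$ for some $n$.
\end{proof}

\begin{cor}
Let $\mu\le\lambda$, and let $k$ be irrational, or rational with denominator at least $\lambda_1$. Then $\WW_{k,\mu}$ embeds in $\WW_{k,\lambda}\otimes\Pi^{\otimes a}\otimes\bg^{\otimes b}$, where $a+b=\frac12(\dim\IO_\lambda-\dim\IO_\mu)$. In particular, this applies to the simple affine vertex algebra $L_k(\slf_N)$.
\end{cor}

\begin{proof}
Join $\mu$ to $\lambda$ by covering relations. At each step we have $q<\lambda_1$, so $k_q\notin\IZ$.
\end{proof}

\section{An obstruction outside type A}

\begin{prop}\label{prop:obstruction}
Let $G$ be simple. Suppose that $\overline{\IO_{f'}}\cap S_f$ is a surface whose components have normalization $\IC^2/\Gamma$, with $\Gamma\subset\mathrm{SL}_2$ finite and not cyclic. Then there is no inverse reduction of localization type from $f$ to $f'$, at any level.
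\end{prop}

\begin{proof}
Suppose that $\Psi$ is one, and that $\Psi(E)=\varphi\in\OO(X)$ is nonconstant. The operator $\varphi_{(0)}$ lowers the weight in $\DD$, so it is locally nilpotent. Since $\Psi$ is injective, $E_{(0)}$ is locally nilpotent and $E$ is $G$-invariant.

The Zhu Poisson algebra of $\mathbf W^k_{G,f}$ is $\OO(G\times S_f)$, and the moment map sends $(g,s)$ to a conjugate of $s$, up to a fixed sign \cite{Ara18}. So $E$ defines a function $\bar E\in\OO(S_f)$ whose Hamiltonian vector field is locally nilpotent. Moreover, $\Psi$ induces a $G$-equivariant map $G\times S_{f'}\times T^*X\to G\times S_f$ that commutes with the moment maps. Dividing by $G$ and restricting to $f'$, we get a map $T^*X\to\IO_{f'}\cap S_f$ along which $\bar E$ pulls back to $\varphi$.

Hence $\bar E$ is nonconstant on some component of the surface. This component is a generically symplectic Poisson subvariety, so the flow of $\bar E$ is a nontrivial $\IG_a$-action on it. The action lifts to the normalization $\IC^2/\Gamma$.

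The corresponding vector field lifts to $\IC^2\smallsetminus\{0\}$ and extends to $\IC^2$. It remains locally nilpotent, because the extension of coordinate rings is integral \cite{Vas}. Its part of top degree is a nonzero, homogeneous, $\Gamma$-invariant, locally nilpotent derivation of $\OO(\IC^2)$. By Rentschler's theorem \cite{Ren}, the kernel of this derivation is generated by a coordinate. We may take that coordinate homogeneous, and it is then linear. So $\Gamma$ preserves a line, and is cyclic, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
In types $C_n$ with $n\ge3$, $D_n$ with $n\ge4$, $E$, $F$ and $G$, the subregular slice in the nilpotent cone is a Kleinian surface of type $D$ or $E$ \cite{Slo}. In type $B_n$ with $n\ge4$, the adjacent pair $[2n-3,3,1]<[2n-1,1,1]$ has a slice of type $D_n$ \cite{KP}. Proposition \ref{prop:obstruction} applies in all these cases.

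In type A, the grading element \eqref{eq:eig} and Theorem \ref{thm:general} treat every adjacent pair. The orbits of $\sof_5$ and $\sof_7$ form the chains
\begin{gather*}
[1^5]<[2^2,1]<[3,1^2]<[5],\\
[1^7]<[2^2,1^3]<[3,1^4]<[3,2^2]<[3^2,1]<[5,1^2]<[7].
\end{gather*}
The first step of each chain is Example \ref{ex:min}. Every other step raises the dimension by two. For these steps, choose $Z$ as follows.
\begin{itemize}
\item On a pair of blocks $[2^2]$, or on the four blocks $[1^4]$, let $Z$ have eigenvalues $\pm\frac12$.
\item On the pair $[3^2]$, let $Z$ have eigenvalues $\pm1$.
\item On the pair $[1^2]$, let $Z$ have eigenvalues $\pm2$ in $\sof_5$ and $\pm3$ in $\sof_7$.
\end{itemize}
In each case $h+Z$ has the eigenvalues of the Dynkin element of the next orbit, so Example \ref{ex:codim2} applies. By parts (i) and (ii) of Theorem \ref{thm:general}, all these maps give inverse reductions of localization type.
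\end{proof}

\end{document}
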